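# The $K(n)$-local sphere in a stable range, and chromatic splitting in large coheight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using the moduli stack of $p$-divisible groups, we compute the cohomology of the Morava stabilizer group $\mathbb G_n$ with coefficients in Morava $E$-theory in cohomological degrees up to about $n/2$. The computation holds at every prime and in every internal degree. We deduce that every nonzero element of the homotopy of the $p$-complete sphere $S$ survives to $L_{K(n)}S$ for all large $n$, that $S$ is a retract of $\prod_n L_{K(n)}S$, and that $L_hS\to L_hL_{K(n)}S$ splits when $n$ is large compared with $h$.

## Introduction

Behrens [Beh] built a spectrum $Q(2)$ from elliptic curves and their isogenies, and found a cofiber sequence
$$D_{K(2)}Q(2)\to L_{K(2)}S\to L_{K(2)}Q(2)$$
at the prime $3$. A moduli problem thus accounts for half of the $K(2)$-local sphere. Behrens and Lawson [BL] later gave analogous constructions at all heights. Two questions lie behind this program. How much of $L_{K(n)}S$ does a moduli problem describe at a general height? And how much of the sphere do the spectra $L_{K(n)}S$ see?

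Chromatic convergence does not answer the second question. It recovers the $p$-complete sphere $S$ from the spectra $L_nS$, but these are glued from the $K(i)$-local spheres, and a class could vanish on every piece. The following conjecture of Hopkins would exclude this.

**Conjecture** (weak chromatic splitting [Hov]). *The map $L_{n-1}S\to L_{n-1}L_{K(n)}S$ admits a retraction.*

The conjecture would give the same splitting for $L_h$ with any $h<n$; the difference $n-h$ is called the coheight. Hovey [Hov] showed that it would make $S$ a retract of the product of its $K(n)$-localizations.

The conjecture is known for $n\le 2$ (see [BGH]). Barthel, Schlank, Stapleton and Weinstein [BSSW] computed $L_0L_{K(n)}S$ for all $n$. Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou [BMR] proved the splitting after $K(n-1)$-localization when $p-1\nmid n-1$. To our knowledge, it has remained open whether $\pi_*S\to\prod_n\pi_*L_{K(n)}S$ is injective.

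Our main result proves Hovey's consequence unconditionally, together with the splitting in large coheight.

**Theorem A.** *Let $p$ be any prime.*

1. *A nonzero element of $\pi_*S$ of Adams–Novikov filtration $s$ has nonzero image in $\pi_*L_{K(n)}S$ for every $n\ge 2s+9$.*
2. *For $i>0$ and $n\ge 2i+11$, the map $\pi_iS\to\pi_iL_{K(n)}S$ is split injective.*
3. *For every infinite set $\Sigma$ of heights, the map $S\to\prod_{n\in\Sigma}L_{K(n)}S$ admits a retraction.*
4. *For each $h$ and all sufficiently large $n$, the map $L_hS\to L_hL_{K(n)}S$ admits a retraction.*

The bound in (1) does not involve the stem. For example, every nonzero element of filtration at most $3$ is detected at every height $n\ge15$. Smashing (3) and (4) with a finite spectrum gives the same statements for its $p$-completion.

Theorem A comes from a computation of the $K(n)$-local Adams–Novikov $E_2$-term. Let $E$ be the Morava $E$-theory of the height $n$ Honda formal group over $k=\mathbb F_{p^n}$. Let $\mathbb W=W(k)$, and let $\mathbb G_n$ be the extended stabilizer group. Write $C^{*,t}(X)$ for the internal degree $t$ part of the cobar complex of $MU_*X$. We call a map of cochain complexes an *$s$-equivalence* if its cone has no cohomology in degrees $\le s$. Such a map is an isomorphism on cohomology in degrees $\le s$.

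**Theorem B.** *Let $X$ be a finite spectrum with cells in even dimensions, and let $n\ge 2s+9$. For every $t$, the product map*
$$C^*(\mathbb G_n;\mathbb W)\otimes C^{*,t}(X)\longrightarrow C^*(\mathbb G_n;E_tX)$$
*is an $s$-equivalence.*

In particular, in these degrees $H^*(\mathbb G_n;E_t)=0$ for $t<0$, and $H^*(\mathbb G_n;\mathbb W)\cong H^*(\mathbb G_n;E_0)$. The last statement is the chromatic vanishing conjecture of [BGH] in a stable range.

The proof passes through an answer to the first question. Let $\mathcal X$ be the moduli stack, over $\mathbb F_p$, of $p$-divisible groups of height $n$ and dimension $1$. Its completion along the locus of connected groups is the quotient of $\operatorname{Spf}E_0/p$ by $\mathbb G_n$. We prove a Lefschetz theorem for this completion.

**Theorem C.** *For $n\ge2$ and every vector bundle $V$ on $\mathcal X$, the restriction*
$$R\Gamma(\mathcal X,V)\longrightarrow C^*(\mathbb G_n;V(E_0/p))$$
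*is an $(n-3)$-equivalence.*

We do not prove the conjecture itself, which is the case $h=n-1$. Theorems A and B give no information at small heights, and we have not tried to optimize their bounds.

Several ideas are borrowed. The comparison of coherent cohomology with $\mathcal O^+$-cohomology on Drinfeld's space is the strategy of [BSSW], where it is used rationally. The resolution in Section 2.3 follows Schneider–Stuhler [SS] and Orlik [Or]. The vanishing in that section is related to the shift in degree that appears in the coheight one calculation of [BMR]. The points specific to this paper are the stable computation on $\mathcal X$ in Part 1, and the induction in Section 2.4 that removes the torsion error terms of $p$-adic Hodge theory.

Part 1 computes the cohomology of $\mathcal X$ in a range. Part 2 proves Theorems C, B and A, in that order. Appendix A contains a continuity statement needed in Part 2.

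*The prime $p$ is arbitrary throughout. Cohomology of profinite groups is continuous unless the group carries the superscript $\delta$. Smash products are not localized. Cochains on spaces have coefficients in $\mathbb F_p$.*

## Part 1: The moduli stack of $p$-divisible groups

Let $\mathcal M$ be the moduli stack of one-dimensional formal groups over $\mathbb F_p$, with its line bundle $\omega$ of invariant differentials. Passing to the formal group gives a map $\mathcal X\to\mathcal M$. Put
$$Z=(BGL(\mathbb Z_p)^+)^\wedge_p .$$

**Theorem 1.0.1.** *There is a map $\tau^*:C^*(Z)\to R\Gamma_{\text{ét}}(\mathcal X,\mathbb F_p)$ with the following property. For $n\ge 2s+7$ and every vector bundle $V$ on $\mathcal M$, the induced product map*
$$C^*(Z)\otimes R\Gamma(\mathcal M,V)\to R\Gamma(\mathcal X,V)$$
*is an $s$-equivalence.*

Here the cohomology of a stack is the limit of the cohomology of the affine schemes mapping to it. For a quasi-coherent sheaf, it is computed by the Čech complex of any affine faithfully flat cover.

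Section 1.1 constructs such a cover of $\mathcal X$, and Section 1.2 collects facts about general linear groups. Section 1.3 defines $\tau^*$. Section 1.4 shows that $\tau^*$ computes the cohomology of the fibers of $\mathcal X\to\mathcal M$ in a range. Section 1.5 assembles the fibers.

### 1.1. An atlas

Let $\widetilde{\mathcal X}$ be the stack of $p$-divisible groups of height $n$ and dimension $1$ over rings in which $p$ is nilpotent. Thus $\mathcal X$ is its reduction modulo $p$.

**Lemma 1.1.1.** *There is a smooth affine formal scheme $\operatorname{Spf}A^0$ over $\mathbb Z_p$ and a formally étale, affine, faithfully flat map $\operatorname{Spf}A^0\to\widetilde{\mathcal X}$, with Čech nerve $\operatorname{Spf}A^\bullet$, such that:*

1. *$A^0$ is $p$-completely étale over $\mathbb Z_p[x_1^{\pm1},\dots,x_{n-1}^{\pm1}]$;*
2. *$\omega$ is trivial over $A^0$, and $p,v_1,\dots,v_{n-1}$ is a regular sequence;*
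3. *each of the $i+1$ maps $A^0/p\to A^i/p$ is flat and relatively perfect.*

*Any given vector bundle on $\mathcal X$ may be assumed trivial over $A^0/p$.*

*Proof.* A unitary Shimura variety of signature $(1,n-1)$ at a split prime is smooth, is formally étale over $\widetilde{\mathcal X}$, and has a point of height $n$ ([HT, §III.4], [BL, Chapters 6, 7, 14]). Its completed local ring at that point is a Lubin–Tate ring. A small affine neighborhood of the point therefore satisfies (1), (2) and the last assertion.

The stack $\widetilde{\mathcal X}$ is the limit of the stacks of truncated groups, and it is formally smooth over each of them [Ill, 4.4]. So $\operatorname{Spf}A^0$ is smooth and affine over each truncated stack, and hence flat and affine over the limit. Over an algebraically closed field, our groups are classified by the height of the connected part. All these heights occur near the chosen point, so the map is surjective.

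For (3), put $U=\operatorname{Spec}A^0/p$. It suffices to show that the relative Frobenius $U\to U\times_{\mathcal X,\phi}\mathcal X$ is an isomorphism. Given $H'$, a group $H$ with an isomorphism $H^{(p)}\cong H'$ is determined by the kernel $K\subset H'[p]$ of its Verschiebung. The finite locally free subgroups $K$ that occur are exactly those for which $K^{(p)}$ is the kernel of the Verschiebung of $H'$. Thus $\phi:\mathcal X\to\mathcal X$ is representable by finitely presented closed subschemes of Grassmannians.

The relative Frobenius is therefore a formally étale map between schemes of finite type. It is bijective on points with values in algebraically closed fields, so it is an isomorphism. ∎

### 1.2. Recollections on general linear groups

We write $TC$ for $p$-complete topological cyclic homology. By [HM, Theorem C],
$$Z\simeq\Omega^\infty\tau_{\ge1}TC(\mathbb Z_p)\simeq\varprojlim_r\,(BGL(\mathbb Z/p^r)^+)^\wedge_p .$$
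The groups $\pi_iTC(\mathbb Z_p)$ are finitely generated over $\mathbb Z_p$, and they equal $\mathbb Z_p$ for $i=0,-1$ ([BM], [Rog]).

Suppose that $Z$ is the limit of a tower of connected simple spaces $Z_j$ whose homotopy groups are finite $p$-groups. Then each tower $\{\pi_iZ_j\}_j$ is pro-isomorphic to $\{\pi_iZ/p^j\}_j$. Induction on Postnikov stages gives
$$\varinjlim H^*(Z_j)\cong H^*(Z).\tag{1.2.1}$$

**Lemma 1.2.2.** *Let $L=\mathbb Z_p^m$ with $m\ge 2e+4$.*

1. *The maps $H^a(Z)\to H^a(GL(L)^\delta;\mathbb F_p)\leftarrow H^a(GL(L);\mathbb F_p)$ are isomorphisms for $a\le e$.*
2. *Let $D$ be a finite-dimensional $\mathbb F_p$-vector space with trivial action. Then $H^a(GL(L);\Lambda^b(L^\vee\otimes D))=0$ for $b>0$ and $a+b\le e$.*

*Proof.* Let $R$ be a commutative local ring, and let $T$ be a polynomial functor of degree at most $b$ on finite free $R$-modules. We use two known results.

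- The group $H_a(GL_m(R);T(R^m))$ has its stable value once $m\ge2(a+b)+4$ ([vdK], [RW, Theorem 5.11]).
- The stable value is zero if $T(0)=0$ ([Bet, Theorem 4.2]; see also [DV, Théorème F.3]).

Apply these with $R=\mathbb Z/p^r$, dualize, and take the colimit over $r$. This proves (2). With constant coefficients, the same argument and (1.2.1) identify $H^a(GL(L);\mathbb F_p)$ with $H^a(Z)$. Stability for $R=\mathbb Z_p$ gives the compatible identification for the discrete group. ∎

### 1.3. The class of the Dieudonné module

Let $H_t$ be the connected one-dimensional $p$-divisible group of height $t$ over $\overline{\mathbb F}_p$, and let $L=\mathbb Z_p^{n-t}$. The group $H_t\oplus\operatorname{Hom}(L,\mathbb Q_p/\mathbb Z_p)$ defines a map
$$BGL(L)^\delta\to\mathcal X(\overline{\mathbb F}_p).\tag{1.3.1}$$

**Proposition 1.3.2.** *There is a map $\tau^*:C^*(Z)\to R\Gamma_{\text{ét}}(\mathcal X,\mathbb F_p)$ whose restriction along (1.3.1) is, for every $t$, induced by the standard map $BGL(L)^\delta\to Z$.*

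*Proof.* Let $R$ be a perfect $\mathbb F_p$-algebra with Frobenius $\phi$, and let $H\in\mathcal X(R)$. The contravariant Dieudonné module $M$ of $H$ is projective of rank $n$ over $W(R)$. It lies in a natural exact sequence
$$0\to\phi^*M\to M\to\lambda\to0,$$
where $\lambda$ is an invertible $R$-module. This gives a path in $\Omega^\infty TC(W(R))$ from $[M]$ to $\phi[M]+i_*[\lambda]$, where $i_*$ is the transfer from $TC(R)$.

Since $R$ is perfect, $TC(R)$ is the fiber of $\phi-1$ on $W(R)$. So $\Omega^\infty TC(R)$ is discrete, and $[\lambda]=1$ there. The resolution $W(R)\xrightarrow{p}W(R)$ of $R$ gives a null-homotopy of $i_*(1)$. We obtain a natural lift of $[M]-n$ to a point
$$\tau(H)\in\Omega^\infty TC(W(R))^{h\phi}.$$

We next identify the target locally. We have $W(R)=\mathbb Z\wedge S_{W(R)}$, where $S_{W(R)}$ denotes the spherical Witt vectors [Lur, 5.2.7]. After $p$-completion $THH(S_{W(R)})=S_{W(R)}$. Hence
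$$\pi_*(THH(W(R))/p)=\pi_*(THH(\mathbb Z_p)/p)\otimes W(R),$$
with $\phi$ acting on the second factor. If $R$ is strictly henselian, then $\phi-1$ is surjective on $W(R)$ with kernel $\mathbb Z_p$. In that case $THH(\mathbb Z_p)\to THH(W(R))^{h\phi}$ is a $p$-adic equivalence of cyclotomic spectra. Since $TC$ is exact, $TC(\mathbb Z_p)\simeq TC(W(R))^{h\phi}$.

The functor $TC/p^j$ commutes with filtered colimits of rings [CMM]. Therefore the constant presheaf $TC(\mathbb Z_p)/p^j$ and the presheaf $TC(W(-))^{h\phi}/p^j$ have the same étale stalks. At each stalk, $\tau(H)$ lies in the base component, because it has rank zero. So $\tau(H)$ defines compatible sections of the constant étale sheaves on the spaces
$$Z_j=\Omega^\infty\tau_{[1,j]}(TC(\mathbb Z_p)/p^j).$$
Perfection does not change the étale site, so these sections are defined for groups over all $\mathbb F_p$-algebras. Pulling back cochains and using (1.2.1) defines $\tau^*$.

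Adding $\operatorname{Hom}(L,\mathbb Q_p/\mathbb Z_p)$ to a group adds $L\otimes W(R)$, with its evident Frobenius, to $M$. It leaves $\lambda$ unchanged. The restriction of $\tau$ along (1.3.1) is thus a translate of the standard map to the connected infinite loop space $Z$. ∎

### 1.4. The fibers over $\mathcal M$

Let $\mathcal F_t$ be the fiber of $\mathcal X\to\mathcal M$ over the formal group of $H_t$.

**Lemma 1.4.1.** *If $n-t\ge2e+4$, then $\tau^*$ induces an isomorphism $H^a(Z)\otimes\overline{\mathbb F}_p\to H^a(\mathcal F_t,\mathcal O)$ for $a\le e$.*

*Proof.* A point of $\mathcal F_t$ is an extension of an étale group of height $n-t$ by $H_t$. Locally in the fpqc topology, the étale group is constant and a basis of its Tate module lifts, so the extension splits. There are no nonzero maps from $H_t$ to an étale group. Hence $\mathcal F_t$ is the classifying stack of the affine group scheme
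$$(L\otimes T_pH_t)\rtimes GL(L).$$

Let $K$ be a $p$-divisible group over $\overline{\mathbb F}_p$. By Cartier duality, representations of $T_pK$ are discrete modules over the ring of functions on $K^\vee$. The local factor of this ring at the identity is a power series ring. So the cohomology of $T_pK$ with trivial coefficients is the exterior algebra on $\operatorname{Lie}K^\vee$. The Hochschild–Serre spectral sequence therefore reads
$$H^a\big(GL(L);\Lambda^b(L^\vee\otimes\operatorname{Lie}H_t^\vee)\big)\Longrightarrow H^{a+b}(\mathcal F_t,\mathcal O).$$
By Lemma 1.2.2, restriction from $\mathcal F_t$ to $BGL(L)^\delta$ is an isomorphism in degrees $\le e$. By Proposition 1.3.2 and the same lemma, so is its composite with $\tau^*$. ∎

### 1.5. Proof of Theorem 1.0.1

Let $\mathcal M^{\ge t}\subset\mathcal M$ be the closed substack where $v_1,\dots,v_{t-1}$ vanish. Let $\mathcal M^{=t}$ be its open substack where $v_t$ is invertible. Use the same notation for their preimages in $\mathcal X$. Let $D^{\ge t}(V)$ be the cone of
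$$C^*(Z)\otimes R\Gamma(\mathcal M^{\ge t},V)\to R\Gamma(\mathcal X^{\ge t},V),$$
and define $D^{=t}(V)$ similarly.

Let $1\le t\le s+2$ and put $e=s+2-t$. Since $n\ge2s+7$, we have $n-t\ge2e+4$. The map $\operatorname{Spec}\overline{\mathbb F}_p\to\mathcal M^{=t}$ is affine and faithfully flat. Flat base change, descent along this map, and Lemma 1.4.1 give
$$H^iD^{=t}(V)=0\qquad\text{for } i\le s+1-t.\tag{1.5.1}$$

We claim that $H^iD^{\ge t}(V)=0$ for all $V$ and all $i\le s+1-t$. We argue by descending induction on $t$. For $t=s+3$ the claim is automatic, since the cone lies in degrees $\ge-1$.

For $t\le s+2$, the section $v_t$ is a non-zero-divisor on both $\mathcal M^{\ge t}$ and $\mathcal X^{\ge t}$. Put $V'=V\otimes\omega^{p^t-1}$. There is a cofiber sequence
$$D^{\ge t}(V)\xrightarrow{v_t}D^{\ge t}(V')\to D^{\ge t+1}(V').$$
By the inductive hypothesis, $v_t$ is injective on $H^i$ for $i\le s+1-t$, whatever $V$ is. So $H^iD^{\ge t}(V)$ injects into the colimit along $v_t$. That colimit is $H^iD^{=t}(V)$, which vanishes by (1.5.1). The case $t=1$ is the theorem. ∎

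## Part 2: The $K(n)$-local sphere

We prove Theorem C by passing to the generic fiber of $\widetilde{\mathcal X}$. Section 2.1 identifies this generic fiber with a quotient of projective space, in which Lubin–Tate space corresponds to the complement of the rational hyperplanes. Section 2.2 introduces a class of sheaves that contains the error terms created by the passage to the generic fiber. Section 2.3 shows that removing the hyperplanes does not affect cohomology in low degrees. The last three sections prove Theorems C, B and A.

We assume $n\ge2$. Let $\mathcal O_C$ be the ring of integers of $C=\mathbb C_p$, and put $\Lambda=\mathcal O_C/p$. For rational $\epsilon>0$, let $p^\epsilon$ denote an element of valuation $\epsilon$. A module is *almost zero* if every $p^\epsilon$ kills it.

*In Sections 2.1–2.3 and Appendix A, modules and sheaves over $\mathcal O_C$ are taken modulo almost zero ones. Cohomology of analytic spaces is taken in the v-topology of [Sch2].*

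### 2.1. The generic fiber

Let $G=GL_n(\mathbb Z_p)$. Let $\mathbb P$ be the adic projective space over $C$ of nonzero linear forms $\ell$ on $\mathbb Z_p^n$, up to scalars. Let $Y\subset\mathbb P$ be the closed set where $\ell$ has nonzero kernel on $\mathbb Z_p^n$. Its complement $\Omega$ is Drinfeld's space.

Let $X_i$ be the sheaf on perfectoid spaces over $C$ given by
$$X_i(R,R^+)=\operatorname{Hom}(A^i,R^\circ).$$
Choose one of the maps $A^0\to A^i$. Let $A^i_\infty$ be the $p$-completion of the ring obtained from $A^i\otimes\mathcal O_C$ by adjoining compatible $p$-power roots of $x_1,\dots,x_{n-1}$. By Lemma 1.1.1(1) and (3), this ring is perfectoid. So $X_i$ is the quotient of an affinoid perfectoid space by $\mathbb Z_p^{n-1}$. In particular, it is quasi-compact and quasi-separated.

For a $p$-divisible group $H$ over $R^\circ$, the Hodge–Tate map $T_pH^\vee\to\omega_H[1/p]$ defines a point of $[\mathbb P/G]$. Thus $X_\bullet$ maps to $[\mathbb P/G]$.

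**Proposition 2.1.1.** *The map $X_0\to[\mathbb P/G]$ is a v-cover with Čech nerve $X_\bullet$, and every geometric point of $[\mathbb P/G]$ lifts to $X_0$. The preimage of $[\Omega/G]$ in $X_i$ is*
$$U_i=\bigcup_{\delta>0}\{|v_1|,\dots,|v_{n-1}|\le|p|^\delta\}.$$

*Proof.* Let $(C',C'^+)$ be an algebraically closed perfectoid field over $C$ with an open and bounded valuation subring. Scholze and Weinstein [SW, Theorem B] classify $p$-divisible groups over $\mathcal O_{C'}$ by their Tate modules with Hodge–Tate filtration. In our case their theorem says that
$$\widetilde{\mathcal X}(\mathcal O_{C'})\to[\mathbb P/G](C',C'^+)$$
is an equivalence of groupoids.

Over $\mathcal O_{C'}$ the connected–étale sequence of any $H$ splits. Modulo some $p^\epsilon$, the connected part has constant height $t$, and so it is isomorphic to $H_t$. Hence $H$ modulo $p^\epsilon$ lifts to the atlas. The atlas is formally étale, so $H$ itself lifts.

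A quasi-compact map that is surjective on points is a v-cover [Sch2, Lemma 12.11]. A quasi-compact, quasi-separated map that is bijective on all such $(C',C'^+)$-points is an isomorphism [Sch2, Lemma 12.5]. These two facts prove the first sentence.

An element of $T_pH^\vee$ is a map $H\to\mu_{p^\infty}$, and the Hodge–Tate map takes its derivative. The derivative vanishes exactly when the map factors through the étale quotient. So a point lies over $\Omega$ exactly when $H$ is connected, that is, when $v_1,\dots,v_{n-1}$ are topologically nilpotent. ∎

### 2.2. Tame sheaves

An $\mathcal O_C$-module $N$ is *almost finitely generated* if, for every $\epsilon$, some finitely generated submodule contains $p^\epsilon N$. This property passes to subquotients. For such an $N$ and any $\epsilon$, there are a finitely presented module $N'$ and maps $N\to N'\to N$ with composite $p^\epsilon$ [Sch1, §2]. If $p$ kills $N$, we may assume that it kills $N'$.

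**Definition 2.2.1.** A *tame sheaf* is a cosimplicial $A^\bullet\otimes\Lambda$-module $V^\bullet$ such that:

- each of the $i+1$ maps $A^i\otimes_{A^0}V^0\to V^i$ is an isomorphism;
- $V^0\cong A^0\otimes N$ for some almost finitely generated $\Lambda$-module $N$.

The ring $A^i$ acts on the almost sheaf $\mathcal O^+$ on $X_i$. By Proposition 2.1.1, the pullbacks of the modules $V^i$ glue to a sheaf $F_V$ of $\mathcal O^+/p$-modules on $[\mathbb P/G]$. Its restriction to $X_0$ is $N\otimes_{\mathcal O_C}\mathcal O^+$.

On an affinoid perfectoid space $\operatorname{Spa}(R,R^+)$, the sheaf $N\otimes\mathcal O^+$ has sections $N\otimes R^+$ and no higher cohomology. This follows from [Sch2, Proposition 8.8] by writing $N$ as a filtered colimit of sums of cyclic modules.

Consequently its cohomology takes cofiltered limits of quasi-compact, quasi-separated spaces, with étale transition maps, to colimits. By descent, the same holds for any sheaf whose restriction to $X_0$ has this form. We call this property *continuity*. It implies that an open subgroup of $G$ preserving a quasi-compact open $W\subset\mathbb P$ acts smoothly on $H^*(W,F_V)$. It also gives the usual Hochschild–Serre spectral sequence for the quotient of $W$.

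Put $P^\bullet(V)=R\Gamma(X_\bullet,F_V)$.

**Lemma 2.2.2.** *The cone of $V^\bullet\to P^\bullet(V)$ has cohomology only in degrees $0,\dots,n-1$, and each of its cohomology modules is a tame sheaf.*

*Proof.* This is the standard computation on a torus; compare [Sch1, §5]. We have
$$A^i_\infty/p=\bigoplus_\alpha (A^i\otimes\Lambda)\,x^\alpha,\qquad\alpha\in(\mathbb Z[1/p]\cap[0,1))^{n-1}.$$
The $j$th generator of $\mathbb Z_p^{n-1}$ acts on the summand $\alpha$ by a root of unity $\zeta^{\alpha_j}$, whose order is the denominator of $\alpha_j$. Therefore
$$P^i(V)\simeq A^i\otimes\bigoplus_\alpha\operatorname{Kos}(N;\zeta^{\alpha_1}-1,\dots,\zeta^{\alpha_{n-1}}-1),$$
where $\operatorname{Kos}$ is the cohomological Koszul complex. This holds for each choice of map $A^0\to A^i$, compatibly with pullback from $i=0$. Flatness then gives the first condition of Definition 2.2.1.

The map from $V^i$ is the inclusion of the degree zero term for $\alpha=0$, which is a direct summand. The remaining cohomology in degree $b$ has the form $A^i\otimes N_b$. Each summand of $N_b$ is a subquotient of a finite sum of copies of $N$.

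If $\alpha$ has denominator $p^r$ with $r\ge1$, the corresponding summand is killed by $\zeta_{p^r}-1$. The valuation of this element tends to zero as $r$ grows, and only finitely many $\alpha$ have a given denominator. So $N_b$ is almost finitely generated. ∎

The ideal $I=(v_1,\dots,v_{n-1})\subset A^\bullet/p$ is cosimplicial. We write $(-)^\wedge$ for derived $I$-completion.

**Lemma 2.2.3.** *Restriction induces an equivalence $P^i(V)^\wedge\simeq R\Gamma(U_i,F_V)$.*

*Proof.* On the open set where all $|v_a|\le|p|^\delta$, a power of $I$ kills $F_V$. So $R\Gamma(U_i,F_V)$ is a limit of complete complexes, and is complete. Let $\mathcal K=\operatorname{Kos}(F_V;v_1,\dots,v_{n-1})$. It suffices to show that $R\Gamma(X_i,\mathcal K)\to R\Gamma(U_i,\mathcal K)$ is an equivalence.

For each $\epsilon$, the space $X_i$ is the union of $U_i$ and the open set $O=\bigcup_a\{|v_a|\ge|p|^\epsilon\}$. The fiber of our map is therefore the fiber of $R\Gamma(O,\mathcal K)\to R\Gamma(O\cap U_i,\mathcal K)$.

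The complex $\mathcal K$ has at most $n$ nonzero cohomology sheaves. Each is killed by every $v_a$, and hence by $p^\epsilon$ over $O$. So $p^{2n\epsilon}$ kills the cohomology of the fiber. Since $\epsilon$ is arbitrary, the fiber is almost zero. ∎

### 2.3. Removing the rational hyperplanes

**Proposition 2.3.1.** *Let $V$ be tame and put $F=F_V$. The fiber of*
$$R\Gamma([\mathbb P/G],F)\to R\Gamma([\Omega/G],F)$$
*has no cohomology in degrees below $n-1$.*

We need a lemma on $p$-adic Lie groups. Let $G(r)$ be the kernel of $G\to GL_n(\mathbb Z/p^r)$. For a closed subgroup $P\subset G$, put $P_r=P\,G(r)$.

**Lemma 2.3.2.** *Let $M$ be an $\mathbb F_p[P_{r_0}]$-module on which an open subgroup acts trivially. For $a<\dim G/P$, the tower $\{H^a(P_r;M)\}_{r\ge r_0}$ of corestriction maps is pro-zero.*

*Proof.* The module $M$ has a finite filtration whose quotients are direct sums of copies of finitely many finite modules. We may therefore assume that $M$ is finite. The groups in the tower are then finite, so it suffices to show that their limit vanishes. By Shapiro's lemma, the limit is $H^a(P_{r_0};M\otimes\mathbb F_p[[P_{r_0}/P]])$.

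Choose a torsion-free open normal pro-$p$ subgroup $U\subset P_{r_0}$ acting trivially on $M$. By Hochschild–Serre, it suffices to prove the vanishing for $U$. As a $U$-module, the coefficients are a finite sum of modules $\mathbb F_p[[U/Q]]$ with $\dim Q=\dim P$. Poincaré duality [Laz] and Shapiro's lemma give
$$H^a(U;\mathbb F_p[[U/Q]])\cong H_{\dim G-a}(Q;\mathbb F_p).$$
This is zero when $\dim G-a>\dim Q$. ∎

*Proof of Proposition 2.3.1.* For a closed set $T\subset\mathbb P$, let $\mathbb F_T$ be the constant sheaf $\mathbb F_p$ on $T$, extended by zero. The fiber in question is $R\operatorname{Hom}(\mathbb F_Y,F)$, computed on $[\mathbb P/G]$. We first resolve $\mathbb F_Y$.

Let $P\subset G$ be the stabilizer of a standard flag $L_0\subsetneq\dots\subsetneq L_d$ of nonzero proper direct summands of $\mathbb Z_p^n$. Write $d(P)=d$. With $e_j$ the standard basis vectors, define
$$T_r=\{\ell:\ |\ell(v)|<|p|^{r-1}\max_j|\ell(e_j)|\text{ for all }v\in L_d\}.$$
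This closed set is preserved by $P_r$. Its complement $W_r$ is quasi-compact, and $\bigcap_rT_r$ is the locus where $\ell(L_d)=0$. Put
$$\mathcal E_P=\varinjlim_r\bigoplus_{g\in G/P_r}\mathbb F_{gT_r}.$$
The stalk of $\mathcal E_P$ at $\ell$ consists of the locally constant functions on the set of flags of type $P$ contained in $\ker\ell$. Forgetting members of flags gives a complex
$$0\to\mathbb F_Y\to\bigoplus_{d(P)=0}\mathcal E_P\to\bigoplus_{d(P)=1}\mathcal E_P\to\cdots.$$

Its stalks vanish off $Y$. At $\ell\in Y$, the stalk is the augmented complex of locally constant cochains on the poset of nonzero summands of $\ker\ell$. This poset has a largest element, and coning off to that element gives a continuous contraction. So the complex is exact.

Since $\dim G/P\ge n-1+d(P)$, it now suffices to show that $R\operatorname{Hom}(\mathcal E_P,F)$ has no cohomology below degree $c=\dim G/P$.

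Let $\mathcal N_r$ be the fiber of $R\Gamma(\mathbb P,F)\to R\Gamma(W_r,F)$. It lies in degrees $\ge0$, and
$$R\operatorname{Hom}(\mathcal E_P,F)=R\varprojlim_rR\Gamma(P_r;\mathcal N_r).$$
For $r'\ge r$, the transition map factors as
$$R\Gamma(P_{r'};\mathcal N_{r'})\to R\Gamma(P_{r'};\mathcal N_r)\xrightarrow{\ \mathrm{cores}\ }R\Gamma(P_r;\mathcal N_r).$$

Fix $r$ and $\epsilon$. By Proposition A.1, some open subgroup acts trivially on $p^\epsilon H^b(\mathcal N_r)$ for all $b<c$. Apply Lemma 2.3.2 to these modules and use the Hochschild–Serre spectral sequence. For $r'$ large, we find that $p^{c\epsilon}$ kills the image of the corestriction in degrees below $c$.

Thus, in these degrees, the tower of cohomology groups becomes pro-zero after multiplication by any positive power of $p$. Its $\varprojlim$ and $\varprojlim^1$ are therefore almost zero. ∎

### 2.4. Proof of Theorem C

For a cosimplicial complex $M^\bullet$ over $A^\bullet/p$, put
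$$K(M)=\operatorname{Tot}\operatorname{fib}\big(M^\bullet\to(M^\bullet)^\wedge\big).$$
This functor is exact. For tame $V$, descent and Lemma 2.2.3 identify $K(P(V))$ with the fiber in Proposition 2.3.1. So $H^aK(P(V))$ is almost zero for $a<n-1$.

We claim that $H^aK(V)$ is almost zero for all $a<n-1$ and all tame $V$. We use induction on $a$, treating all tame sheaves at once. The induction starts because the derived completion of a module lies in degrees $\ge1-n$.

Suppose that the claim holds in degrees below $a$. Let $Q$ be the cone of $V\to P(V)$. By Lemma 2.2.2, $Q$ is a finite extension of tame sheaves placed in degrees $\ge0$. So $H^{a-1}K(Q)$ is almost zero. The exact sequence
$$H^{a-1}K(Q)\to H^aK(V)\to H^aK(P(V))$$
completes the inductive step.

Now let $V$ be a vector bundle on $\mathcal X$, and choose the atlas so that $V$ is trivial on it. Then $V\otimes\Lambda$ is tame. Choose an $\mathbb F_p$-linear map $\rho:\Lambda\to\mathbb F_p$ with $\rho(p^{1/2})=1$. The identity of $K(V)$ factors as
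$$K(V)\to K(V\otimes\Lambda)\xrightarrow{p^{1/2}}K(V\otimes\Lambda)\xrightarrow{\rho}K(V).$$
Hence $H^aK(V)$ is actually zero for $a<n-1$.

It remains to identify $K(V)$. The ideal $I$ is generated by a regular sequence, so the derived completion of $V^i$ is the ordinary one. By Lubin–Tate theory, the closed substack of $\mathcal X$ defined by $I^j$ is the quotient of $\operatorname{Spec}E_0/(p,I^j)$ by $\mathbb G_n$. Therefore
$$\operatorname{Tot}(V^\bullet)^\wedge=R\varprojlim_jR\Gamma(\mathcal X,V/I^j)=C^*(\mathbb G_n;V(E_0/p)).$$
So $K(V)$ is the fiber of the map in Theorem C, and the cone of that map has no cohomology in degrees $\le n-3$. ∎

### 2.5. Proof of Theorem B

Let $n\ge2s+9$, and let $V$ be a vector bundle on $\mathcal M$. By Theorem 1.0.1 and Theorem C, the map
$$C^*(Z)\otimes R\Gamma(\mathcal M,V)\to C^*(\mathbb G_n;V(E_0/p))\tag{2.5.1}$$
is an isomorphism on cohomology in degrees $\le s+1$.

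The classes from $Z$ are étale classes, and étale cohomology is unchanged by nilpotent thickenings. So for $V=\mathcal O$, the map (2.5.1) factors as
$$C^*(Z)\xrightarrow{\alpha}C^*(\mathbb G_n;k)\xrightarrow{\beta}C^*(\mathbb G_n;E_0/p).$$
The equivariant projection $E_0/p\to k$ shows that $\beta$ is split injective. Hence $\alpha$ and $\beta$ are both isomorphisms in degrees $\le s+1$. We may therefore replace $C^*(Z)$ by $C^*(\mathbb G_n;k)$ in (2.5.1), for every $V$.

Both sides of Theorem B vanish for odd $t$. For even $t$, let $V$ be the vector bundle on $\mathcal M$ associated with the degree $t$ part of $MU_*X/p$. Its cohomology is computed by $C^{*,t}(X)/p$. We have just shown that the map of Theorem B is an $s$-equivalence modulo $p$. Its source and target are complexes of $p$-complete, torsion-free groups, so it is an $s$-equivalence. ∎

### 2.6. Proof of Theorem A

Put $MU^\bullet=MU^{\wedge(\bullet+1)}$ and $T_N=\operatorname{Tot}_N(S\wedge MU^\bullet)$. The fiber of $S\to T_N$ is $S\wedge\overline{MU}^{\wedge(N+1)}$, where $\overline{MU}$ is the fiber of the unit of $MU$. This spectrum is $(N+1)$-connective. An element of $\pi_*S$ vanishes in $T_N$ exactly when its Adams–Novikov filtration exceeds $N$.

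Let $\Phi_n$ be the fiber of $S\to L_{K(n)}S$.

**Proposition 2.6.1.** *Let $n\ge2s+9$ and $0\le N\le s$. The composite $\Phi_n\to S\to T_N$ factors through a composite of $s+1-N$ maps, each of which is zero on $\pi_*$ and on $MU_*$.*

*Proof.* Put $E^\bullet=L_{K(n)}E^{\wedge(\bullet+1)}$. Then $\pi_*E^\bullet$ is the cosimplicial group of continuous cochains of $\mathbb G_n$ with values in $E_*$ [DH]. Let $B^\bullet$ be the spherical Witt vectors of the cosimplicial perfect ring $C(\mathbb G_n^\bullet,k)$. Their universal property gives a cosimplicial ring map $B^\bullet\to E^\bullet$.

Evaluation at the identity gives a map from $B^\bullet$ to the constant object $S_{\mathbb W}$. The unit $S\to S_{\mathbb W}$ splits. Hence the unit $S\to B^\bullet$ has a cosimplicial retraction.

Define $J^\bullet$ by the cofiber sequence
$$B^\bullet\wedge MU^\bullet\to E^\bullet\wedge MU^\bullet\to J^\bullet.$$
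Smash this sequence with a finite even complex $X$. The first map is then injective on homotopy groups, because its source is torsion-free and it is injective rationally. Each $E^i$ is complex orientable, so its $MU$-resolution is split.

The Eilenberg–Zilber theorem now identifies $\pi_t(J^\bullet\wedge X)$, up to quasi-isomorphism, with the cone in Theorem B. So this complex has no cohomology in degrees $\le s$. Take $X$ to be the sphere, and then pass to the colimit over the skeleta of $MU$. We find that $\pi_*J^\bullet$ and $MU_*J^\bullet$ have no cohomology in degrees $\le s$.

For any cosimplicial spectrum, the image of $\pi_*\operatorname{Tot}_{a+1}\to\pi_*\operatorname{Tot}_a$ is filtered by subquotients of the cohomotopy groups $\pi^b\pi_*$ with $b\le a$. Also $\operatorname{Tot}_a$ commutes with smashing with $MU$. So $\operatorname{Tot}_{a+1}J^\bullet\to\operatorname{Tot}_aJ^\bullet$ is zero on $\pi_*$ and on $MU_*$ for $a\le s$.

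Finally, the unit $S\to E^\bullet\wedge MU^\bullet$ factors through $L_{K(n)}S$. Taking fibers gives a factorization of $\Phi_n\to T_N$ as
$$\Phi_n\to\Sigma^{-1}\operatorname{Tot}_{s+1}J^\bullet\to\Sigma^{-1}\operatorname{Tot}_NJ^\bullet\to\operatorname{Tot}_N(B^\bullet\wedge MU^\bullet)\to T_N,$$
where the last map is induced by the retraction. ∎

We use the following elementary fact, which is proved by induction on cells. A composite of $c$ maps that vanish on $\pi_*$ vanishes on maps from any complex with $c$ cells.

*Proof of (1).* Take $N=s$ in Proposition 2.6.1. An element of $\pi_*S$ that vanishes in $L_{K(n)}S$ lifts to $\Phi_n$. It therefore vanishes in $T_s$, so its filtration exceeds $s$. ∎

*Proof of (2).* Take $N=i$ and $s=i+1$. Then $\Phi_n\to T_i$ is zero on homotopy modulo $p^j$, for every $j$. Suppose that $x\in\pi_iS$ becomes divisible by $p^j$ in $L_{K(n)}S$. Its image in $\pi_i(S/p^j)$ lifts to $\Phi_n/p^j$, and hence vanishes in $T_i/p^j$. So $x$ is divisible by $p^j$ in $\pi_iT_i=\pi_iS$.

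The finite group $\pi_iS$ thus embeds as a pure subgroup of $\pi_iL_{K(n)}S$. A finite pure subgroup is a direct summand. ∎

*Proof of (3).* Let $X$ be a finite spectrum with $c\ge1$ cells, all of dimension at most $N$, where $N\ge0$. Then $[X,S]\to[X,T_N]$ is injective. Apply Proposition 2.6.1 with $s=N+c-1$. It shows that $[X,S]\to[X,L_{K(n)}S]$ is injective for all large $n$.

Let $\Phi$ be the fiber of $S\to\prod_{n\in\Sigma}L_{K(n)}S$. We have shown that $\Phi\to S$ is a phantom map. The $p$-complete sphere is a Brown–Comenetz dual, so every phantom map into it is null. The retraction follows. ∎

*Proof of (4).* The case $h=0$ follows from the case $h=1$, so let $h\ge1$. By the Hopkins–Ravenel theorem [Rav, Chapter 8], $L_hS$ lies in the thick subcategory generated by modules over the height $h$ Morava $E$-theory $E_h$. We draw two consequences.

First, for some $N$ the map $\overline{MU}^{\wedge(N+1)}\wedge L_hS\to L_hS$ is null. So $S\to L_hS$ factors through $T_N$.

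Second, $\pi_*E_h$ has finite global dimension. So for some $c\ge1$, the spectrum $L_hS$ is a retract of a $c$-stage extension of $E_h$-modules with injective homotopy groups. A map into such a module is determined by its effect on $E_h$-homology. By Landweber exactness, it therefore becomes null after precomposition with any map that is zero on $MU_*$. Hence a map into $L_hS$ becomes null after precomposition with $c$ such maps.

The numbers $N$ and $c$ depend only on $p$ and $h$. Put $s=N+c-1$ and let $n\ge2s+9$. By Proposition 2.6.1, the composite $\Phi_n\to S\to L_hS$ is null. So $S\to L_hS$ extends over $L_{K(n)}S$. Applying $L_h$ to the extension gives the retraction. ∎

## Appendix A: Uniform smoothness

Consider a $\Lambda$-module with a linear action of an open subgroup of $G$. Call it *$\epsilon$-trivial* if $p^\epsilon(g-1)$ acts as zero for all $g$ in some smaller open subgroup. Call it *uniformly smooth* if it is $\epsilon$-trivial for every $\epsilon>0$.

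Both properties pass to subquotients. An extension of an $\epsilon$-trivial module by an $\epsilon'$-trivial module is $(\epsilon+\epsilon')$-trivial. Indeed, $g^p-1=(g-1)^p$ on such a module, and the $p$th powers of an open subgroup contain an open subgroup.

**Proposition A.1.** *Let $V$ be tame, and let $W\subset\mathbb P$ be a quasi-compact open set. Then every $H^b(W,F_V)$ is uniformly smooth. The same therefore holds for the cohomology of the fiber of $R\Gamma(\mathbb P,F_V)\to R\Gamma(W,F_V)$.*

*Proof.* Let $U$ be an affinoid space étale over $\mathbb P$. The action of a small enough open subgroup of $G$ lifts to $U$, uniquely up to shrinking the subgroup [Sch3, Corollary 2.5].

We first treat constant coefficients. The ring $\mathcal O^+(U)/p$ is a finitely generated $\Lambda$-algebra, by the Grauert–Remmert finiteness theorem. Each $H^j(U,\mathcal O^+/p)$ is almost finitely generated over this ring, by Zavyalov's theorem that nearby cycles of $\mathcal O^+/p$ are almost coherent [Zav]. The actions on the ring and on the module are smooth. Given $\epsilon$, we can thus find an open subgroup fixing generators of the ring and generators of a submodule that contains $p^\epsilon H^j$. So $H^j(U,\mathcal O^+/p)$ is uniformly smooth.

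For $\varpi$ dividing $p$, there is a resolution
$$0\to\mathcal O_C/\varpi\to\Lambda\xrightarrow{\varpi}\Lambda\xrightarrow{p/\varpi}\Lambda\to\cdots.$$
It follows that $H^j(U,N'\otimes\mathcal O^+)$ is uniformly smooth for every finitely presented $\Lambda$-module $N'$.

Now write $V^0=A^0\otimes N$ and $F=F_V$. Given $\epsilon$, choose a finitely presented $\Lambda$-module $N'$ through which $p^\epsilon:N\to N$ factors. Put $F'=N'\otimes\mathcal O^+$, a sheaf on $[\mathbb P/G]$.

Every geometric point of $\mathbb P$ lifts to $X_0$, by Proposition 2.1.1. At each such point, $p^\epsilon:F\to F$ therefore factors through $F'$. Since $N$ is almost finitely presented, the sheaves of homomorphisms among $F$ and $F'$ restrict on $X_0$ to sheaves of the form $N''\otimes\mathcal O^+$. So they have the continuity property of Section 2.2, and each factorization spreads out to an étale neighborhood. Because we work with almost modules, we allow one further factor of $p^\epsilon$ in doing so.

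By quasi-compactness, we obtain an affinoid étale cover $U\to W$ and maps $F\to F'\to F$ over $U$ with composite $p^{2\epsilon}$. By continuity again, these maps are equivariant for a small enough open subgroup.

The terms $U^{(i)}$ of the Čech nerve of $U\to W$ are affinoid. By the constant case, each $H^j(U^{(i)},F)$ is $3\epsilon$-trivial. The Čech spectral sequence then shows that $H^b(W,F)$ is $3(b+1)\epsilon$-trivial. Since $\epsilon$ was arbitrary, the proposition follows. ∎
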